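\documentclass[a4paper,11pt]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newenvironment{Pf}{\medskip\noindent{\bf Proof: }}{\hfill$\diamondsuit$\medskip}

\newcommand{\Kill}{\mathrm{Kill}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\z}{\mathfrak{z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\wt}{\widetilde}

\begin{document}

\title{A Frobenius theorem of linear order for Cartan geometries}
\author{Claude}
\date{Autonomous unpublished manuscript}
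\maketitle

\section{Introduction}

Singer proved that local homogeneity of a Riemannian $n$-manifold can be read from the first $n(n-1)/2$ covariant derivatives of its curvature \cite{singer}. Nomizu showed that near a generic point, an infinitesimal isometry preserving all of these derivatives comes from a Killing field \cite{nomizu}. Gromov's Frobenius theorem gives such an integrability statement for rigid geometric structures \cite{gromov.rgs}. Melnick proved a version for Cartan geometries: on a compact real-analytic Cartan geometry, all Killing generators of some finite order integrate to local Killing fields \cite[3.11]{melnick}. This order depends on the manifold and is not effective. For smooth geometries modeled on $G/P$, Pecastaing showed that order $\dim G+1$ suffices on an open dense set, and that $\dim P$ derivatives detect local homogeneity \cite{pecastaing} (see also \cite{frances}).

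For affine connections and pseudo-Riemannian metrics these bounds are quadratic in $n$, as are those of Karlhede \cite{karlhede} and Podest\`a--Spiro \cite{ps}. To my knowledge, no subquadratic bound was known for affine connections or in arbitrary signature. In the Riemannian case, Singer's bound was lowered to $3n-5$ by Yamato \cite{yamato} and to $3n/2-1$ by Gromov \cite{gromov.pdr}. The maximal length of a chain of subalgebras of $\mathfrak{so}(n)$, computed in \cite{bls}, gives about $5n/4$ for homogeneity and $9n/4$ for Killing generators. In the other direction, Gilkey and Nik\v cevi\'c showed that at least $\min(p,q)$ derivatives are needed in signature $(p,q)$ \cite{gn1}. Gilkey conjectured that $\min(p,q)+1$ is the exact number, and Milson and Pelavas refuted this in signature $(1,3)$ \cite{mp}.

This article shows that the true orders are linear in $n$, and determines them up to an additive constant for affine connections and for every signature with $p,q\geq 2$. The following table summarizes the Frobenius theorem (\ref{thm.frobenius}), the homogeneity theorem (\ref{thm.singer}), and the examples (\ref{thm.affine}, \ref{thm.metric}, \ref{thm.riem}).

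\begin{center}\small
\begin{tabular}{l|cc|cc}
 & \multicolumn{2}{c|}{integration of Killing generators} & \multicolumn{2}{c}{local homogeneity}\\
 & suffices & can fail & suffices & can fail\\ \hline
reductive, e.g.\ affine & $4n$ & $4n-13$ & $3n$ & $3n-11$\\
pseudo-Riemannian & $3n$ & $3n-13$ & $2n$ & $2n-11$\\
Riemannian & $2n+O(\log^2 n)$ & $n-3$ & $n+O(\log^2 n)$ & $n-4$\\
parabolic & $6n$ & & $5n$ &
\end{tabular}
\end{center}

The first column holds on an open dense set. At other points the order must be increased by the vanishing order of a Jacobian minor. This is finite everywhere in the analytic case, so Melnick's theorem is recovered with an explicit order. The upper bounds in the second row hold in every signature, and the failures occur whenever $p,q\ge2$. The third row shows that Singer's Riemannian constant is asymptotic to $n$. Some leading constants remain undetermined (question \ref{question}).

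The upper bounds come from following one component of the curvature along one $\omega$-constant vector field. All the resulting functions are invariant under a subalgebra of $\p$ of codimension $O(n)$, so only $O(n)$ of them can be independent. The closest earlier idea that I know is Jentsch's estimate of the Singer invariant by linear relations among derivatives of the Jacobi operator \cite{jentsch}. The symbols of section \ref{sec.symbols} are the standard ones of the formal theory of differential equations, and the integration step \ref{prop.integrate} follows \cite{nomizu,pecastaing}. The examples adapt a device from \cite{gn1}, where coordinates are multiplied by independent functions of one variable. The Riemannian example is suggested by Meusers's homogeneous spaces of large Singer invariant \cite{meusers}.

\begin{definition}
A \emph{Cartan geometry} $(M,B,\omega)$ modeled on $G/P$ consists of a principal $P$-bundle $\pi:B\to M$ and a $P$-equivariant $\g$-valued $1$-form $\omega$ on $B$ that trivializes $TB$ and sends each fundamental vector field to its generator in $\p$.
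\end{definition}

Throughout, the geometry is $C^\infty$, the manifold $M$ is connected of dimension $n\geq2$, and $\p$ contains no nonzero ideal of $\g$. Set $T=\g/\p$. The letter $s$ will denote any one of the following numbers that applies to the geometry.
\begin{enumerate}
\item $s=\dim P$, for any model.
\item $s=3n$, for a \emph{reductive} model: $\g=T\oplus\p$ with $[\p,T]\subseteq T$. This covers affine connections, with or without torsion.
\item $s=2n$, for a \emph{metric} geometry, that is, the Levi-Civita geometry of a metric of any signature.
\item $s=5n$, for a \emph{parabolic} model: $\g=\g_-\oplus\g_0\oplus\g_+$ is graded semisimple and $\p=\g_0\oplus\g_+$. This covers conformal, projective and nondegenerate CR structures.
\item $s=n+\lceil 12(1+\log_2n)^2\rceil$, for a Riemannian metric.
\end{enumerate}
In (2) the algebra $\p$ acts faithfully on $T$, and in (4) the algebra $\g_0$ acts faithfully on $\g_-$, because each kernel is an ideal of $\g$.

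\section{Symbols of Killing generators}
\label{sec.symbols}

For $X\in\g$, write $\wt X=\omega^{-1}(X)$. The curvature is the $P$-equivariant function $K:B\to V=\wedge^2T^*\otimes\g$ given by
\begin{equation}
\label{eq.structure}
\omega[\wt X,\wt Y]=[X,Y]-K(X,Y)
\end{equation}
(see \cite[5.3]{sharpe}). Its derivatives $D^rK(X_1,\dots,X_r)=\wt X_1\cdots\wt X_r.K$ are also equivariant \cite[3.1]{melnick}. Put $\D^rK=(K,\dots,D^rK)$. Let $\A_r$ be the algebra of functions generated by the constants and the components of $\D^{r-1}K$, with $\A_0=\RR$. Then $\wt X.\A_r\subseteq\A_{r+1}$.

\begin{definition}
The \emph{Killing generators of order $r$} at $b\in B$ form the space
$$\Kill^r(b)=\{A\in\g \ :\ (\wt A.f)(b)=0\ \mbox{ for all } f\in\A_r\}$$
Its dimension is $k_r(b)$. The point $b$ is \emph{$L$-regular} if $k_1,\dots,k_L$ are constant near $b$. An element $A\in\g$ \emph{integrates} at $b$ if $A=\omega_b(Z)$ for a vector field $Z$ near $b$ commuting with every $\wt X$.
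\end{definition}

Such fields $Z$ are exactly the lifts of local Killing fields of $M$ \cite[3.7]{melnick}. They annihilate every $\A_r$, so an element that integrates lies in every $\Kill^r(b)$. The functions $k_r$ are upper semicontinuous and constant on fibers, so the $L$-regular points are open and dense. By equivariance, $\p\cap\Kill^r(b)$ is the stabilizer of $\D^{r-1}K(b)$ in $\p$.

\begin{proposition}
\label{prop.symbol}
For $A\in\Kill^r(b)$, the expression $(\wt A\wt X_1\cdots\wt X_r.K)(b)$ is symmetric in $X_1,\dots,X_r$, and vanishes if some $X_i$ lies in $\p$.
\end{proposition}

\begin{Pf}
By (\ref{eq.structure}), exchanging two adjacent fields changes $\wt X_1\cdots\wt X_r.K$ by a function with components in $\A_r$. If $X_1\in\p$, then by equivariance $\wt X_1\cdots\wt X_r.K$ is a linear function of $D^{r-1}K$, so its components lie in $\A_r$. In both cases $\wt A$ annihilates these components at $b$.
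\end{Pf}

The \emph{symbol} of $A\in\Kill^r(b)$ is the homogeneous polynomial of degree $r$
$$\sigma_A:T\to V,\qquad \sigma_A(X)=(\wt A\wt X^r.K)(b)$$
It vanishes exactly when $A\in\Kill^{r+1}(b)$. Let $\Sigma_r$ be the complex span of the symbols of degree $r$ at $b$. Then
$$\dim\Sigma_r=k_r(b)-k_{r+1}(b),\qquad\mbox{so}\qquad \sum_r\dim\Sigma_r\leq\dim G$$
The space $\Sigma_r$ is constructed equivariantly from $\D^{r+1}K(b)$, so it is invariant under $\p\cap\Kill^{r+2}(b)$. Arguments of symbols may be complex, and $\partial_Y$ denotes the directional derivative of a polynomial on $T$.

\begin{proposition}
\label{prop.derivative}
Let $b$ be $L$-regular, $1\le r\le L$, and $\sigma\in\Sigma_r$. Then $\partial_Y\sigma\in\Sigma_{r-1}$ for all $Y$, and for all $X,Y,W$,
\begin{equation}
\label{eq.bianchi}
r\,\sigma(X)(Y,W)=(\partial_Y\sigma)(X)(X,W)-(\partial_W\sigma)(X)(X,Y)
\end{equation}
\end{proposition}

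\begin{Pf}
By linearity, we may take $\sigma=\sigma_A$ and real vectors. Because $k_r$ is constant near $b$, the vector $\wt A(b)$ extends to a local field $Z$ with $Z.\A_r=0$. For $f\in\A_r$,
\begin{equation}
\label{eq.bracket}
[Z,\wt Y].f=Z\wt Y.f
\end{equation}
The right side vanishes for $f\in\A_{r-1}$, so $\omega_b[Z,\wt Y]\in\Kill^{r-1}(b)$. Taking $f=\wt X^{r-1}.K$ shows that this generator has symbol $\frac1r\partial_Y\sigma$.

By (\ref{eq.structure}) and the Jacobi identity, the cyclic sum of $(\wt U.K)(Y,W)$ over $U,Y,W\in\g$ has components in $\A_1$. Applying $\wt A\wt X^{r-1}$ at $b$ shows that the cyclic sum of $(\partial_U\sigma)(X)(Y,W)$ is zero. Now set $U=X$ and use Euler's identity $(\partial_X\sigma)(X)=r\sigma(X)$.
\end{Pf}

In a metric geometry, the values of $K$, and hence of the symbols, are algebraic curvature tensors. We view them as $4$-linear forms.

\begin{corollary}
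\label{cor.sectional}
In a metric geometry, let $b$ be $L$-regular and $2\le r\le L$. If $\sigma\in\Sigma_r$ and $\sigma(X)\neq0$, then $\sigma'(X)(X,Y,X,Y)\neq0$ for some $\sigma'\in\Sigma_{r-2}$ and some $Y$.
\end{corollary}

\begin{Pf}
By the pair symmetry of curvature tensors, (\ref{eq.bianchi}) holds in each pair of arguments. Applying it to the first pair and then to the second gives $\sigma'\in\Sigma_{r-2}$ with $\sigma'(X)(X,Y_1,X,Y_2)\ne0$ for some $Y_1,Y_2$. This bilinear form in $(Y_1,Y_2)$ is symmetric, so it is nonzero on the diagonal.
\end{Pf}

\section{Frobenius theorem}

The next proposition is the source of all the upper bounds. For $X\in\g_\CC$ and $\lambda\in V_\CC^*$, let
$$\z(X,\lambda)=\{S\in\p_\CC \ :\ [S,X]=0\ \mbox{ and }\ \lambda(S.v)=0\ \mbox{ for all } v\in V\}$$
Write $\p_c$ for the complexification of $\p\cap\Kill^c(b)$; thus $\p_0=\p_\CC$. Given $b$ and $L$, put
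$$\nu=\left\{\begin{array}{ll}0&\mbox{if }\Kill^{L+1}(b)+\p=\g\\ n&\mbox{otherwise}\end{array}\right.$$

\begin{proposition}
\label{prop.count}
Let $b$ be $L$-regular and $0\le c\le l\le L$. If $\lambda(\sigma(X))\neq0$ for some $\sigma\in\Sigma_l$, then
$$l-c+1\ \leq\ \nu+\dim\big(\p_c/(\p_c\cap\z(X,\lambda))\big)$$
\end{proposition}

\begin{Pf}
Define linear forms on $\g_\CC$ by
$$\phi_r(A)=\big(\wt A\wt X^r.\lambda(K)\big)(b)$$
If $S\in\z(X,\lambda)$, then $\wt S$ commutes with $\wt X$ by (\ref{eq.structure}), and $\wt S.\lambda(K)\equiv0$ by equivariance. Hence every $\phi_r$ vanishes on $\z(X,\lambda)$.

By definition, $\phi_r$ vanishes on $\Kill^{r+1}(b)$. For $r\le l$ it does not vanish on $\Kill^r(b)$, because $\partial_X^{l-r}\sigma$ lies in $\Sigma_r$ and its value at $X$ is a nonzero multiple of $\sigma(X)$. Therefore $\phi_c,\dots,\phi_l$ are linearly independent on $\Kill^c(b)_\CC$. Since $\p_c$ has codimension at most $n$ in this space, the inequality follows when $\nu=n$.

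If $\nu=0$, then $\Kill^r(b)_\CC=\p_r+\Kill^{r+1}(b)_\CC$ for $r\le L$. So $\phi_r$ is nonzero on $\p_r$ for $r\le l$, and $\phi_c,\dots,\phi_l$ are already independent on $\p_c$.
\end{Pf}

\begin{proposition}
\label{prop.stabilize}
If $b$ is $L$-regular and $\Kill^L(b)\neq\Kill^{L+1}(b)$, then $L<\nu+s$.
\end{proposition}

\begin{Pf}
The hypothesis says $\Sigma_L\ne0$. In cases (1)--(4) we apply proposition \ref{prop.count} with $c=0$. Case (1) follows by taking $l=L$. In the other cases we may assume $L\geq2$.

\emph{Reductive case.} Write each symbol as $\tau+\theta$, according to $\g=T\oplus\p$. We claim that some element of $\Sigma_{L-1}$ or $\Sigma_{L-2}$ satisfies, for some $X,Y\in T$,
$$\tau(X)(X,Y)\neq0\qquad\mbox{or}\qquad\theta(X)(X,Y)\,X\neq0$$
If not, then (\ref{eq.bianchi}) shows that every element of $\Sigma_L$ or $\Sigma_{L-1}$ has $\tau=0$ and $\theta(X)(Y,W)X\equiv0$. For an element of $\Sigma_L$, differentiate the last identity in $X$:
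$$(\partial_U\theta)(X)(Y,W)\,X+\theta(X)(Y,W)\,U=0$$
The first term is zero because $\partial_U\theta\in\Sigma_{L-1}$. Thus $\theta=0$ and $\Sigma_L=0$, a contradiction.

Choose $\xi\in T^*$ that is nonzero on the vector given by the claim. Accordingly, let $\lambda(v)$ be $\xi(v_T(X,Y))$ or $\xi(v_\p(X,Y)X)$. Then $\z(X,\lambda)$ contains every $S\in\p$ with $SX=SY=0$ and $\xi\circ S=0$. Since $X$ and $Y$ are independent, these conditions have codimension $3n-2$ in $\mathfrak{gl}(T)$. Hence $L-1\le\nu+3n-2$.

\emph{Metric case.} Corollary \ref{cor.sectional} gives $l=L-2$ and $\lambda(v)=\langle v_\p(X,Y)X,Y\rangle$. The conditions $SX=SY=0$ have codimension $2n-3$ in $\mathfrak{so}(T)$. Hence $L-1\le\nu+2n-3$.

\emph{Parabolic case.} By (\ref{eq.bianchi}), there are $\sigma\in\Sigma_{L-1}$ and $X,Y\in\g_-$ with $\sigma(X)(X,Y)\neq0$. Write $E=E_-+E_0+E_+$ for $E\in\g$. By faithfulness and Killing duality, $\g^*$ is spanned by the forms
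$$E\mapsto\xi(E_-),\qquad E\mapsto\xi([E_0,W]),\qquad E\mapsto\langle W,E_+\rangle$$
with $W\in\g_-$ and $0\ne\xi\in\g_-^*$. One of them, say $\beta$, is nonzero on $\sigma(X)(X,Y)$. Let $\lambda(v)=\beta(v(X,Y))$. Then $\z(X,\lambda)$ contains every $S\in\g_0$ that annihilates $X,Y,W$ and $\xi$. These are at most $4n-1$ conditions, and $\g_0$ has codimension $n$ in $\p$. Hence $L\le\nu+5n-1$.

The Riemannian case is proposition \ref{prop.riem} below.
\end{Pf}

\begin{proposition}
\label{prop.integrate}
If $k_m$ and $k_{m+1}$ are equal and constant near $b$, then every element of $\Kill^m(b)$ integrates.
\end{proposition}

\begin{Pf}
Near $b$, the spaces $\omega^{-1}(\Kill^m)=\omega^{-1}(\Kill^{m+1})$ form a subbundle $\mathcal K$ of $TB$. Define a linear connection on $TB$ by $\nabla_{\wt X}Z=[\wt X,Z]$. By (\ref{eq.bracket}), it preserves $\mathcal K$. Write $[\wt X,\wt Y]=\sum c_i\wt E_i$ for a basis $E_i$ of $\g$. The curvature of $\nabla$ on $\wt X,\wt Y$ sends $Z$ to
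$$[[\wt X,\wt Y],Z]-\sum c_i[\wt E_i,Z]=-\sum(Z.c_i)\wt E_i$$
The $c_i$ lie in $\A_1$, so $\nabla$ is flat on $\mathcal K$. Thus every vector of $\mathcal K_b$ extends to a parallel field, and parallel fields commute with every $\wt X$.
\end{Pf}

Now let $F=\D^{n+s-1}K$. For $b\in B$, let $\rho(b)$ be the largest rank that $\dd F$ attains in every neighborhood of $b$.

\begin{definition}
The \emph{degeneracy} $\mu(x)\in\{0,1,\dots,\infty\}$ at $x=\pi(b)$ is the least order of vanishing at $b$ of a $\rho(b)\times\rho(b)$ minor of $\dd F$. The empty minor equals $1$.
\end{definition}

This number is independent of the local frame of $TB$ used to compute the minors and, by equivariance, of the choice of $b$ over $x$. It is zero exactly where $F$ has locally constant rank, which is an open dense set. It is finite everywhere if the geometry is real-analytic.

\begin{theorem}
\label{thm.frobenius}
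Let $(M,B,\omega)$ be a $C^\infty$ Cartan geometry, and suppose $\mu(x)<\infty$. Then every Killing generator of order $n+s+\mu(x)$ at a point over $x$ integrates to a local Killing field.

In particular, on an open dense subset of $M$, order $4n$ suffices for reductive models, $3n$ for metrics, $6n$ for parabolic models, and $2n+O(\log^2n)$ for Riemannian metrics. If the geometry is real-analytic and $M$ is compact, then $\mu$ is bounded and order $n+s+\max\mu$ suffices at every point.
\end{theorem}

\begin{Pf}
Fix $b$ over $x$. Put $m=n+s$, $\rho=\rho(b)$, $\mu=\mu(x)$, and $N=\dim G$. Choose a $\rho\times\rho$ minor $\Delta$ of order $\mu$ at $b$. Let $U$ be a neighborhood of $b$ on which $\dd F$ has rank at most $\rho$ and $\Delta$ vanishes to order at most $\mu$ at each point.

The $(m+1)$-regular points of $U$ where $\Delta\neq0$ form an open dense subset of $U$. There $k_m=N-\rho$, and $k_{m+1}=k_m$ by proposition \ref{prop.stabilize}. Proposition \ref{prop.integrate} then gives $k_r=N-\rho$ on this subset for all $r\geq m$. By semicontinuity, $k_r\geq N-\rho$ on all of $U$.

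We show that $k_{m+\mu}(b')\le N-\rho$ for each $b'\in U$. Let $\varphi_X^t$ be the flow of $\wt X$. For $A\in\g$, define a vector field near $b'$ by
$$Z_A(\varphi_X^1b')=(\varphi^1_X)_*\wt A(b'),\qquad X\in\g\ \mbox{ small}$$
As $A$ runs through a basis of $\g$, these fields form a local frame. Moreover,
$$\left.\frac{\dd^j}{\dd t^j}\right|_0(Z_A.F)(\varphi^t_Xb')=(\wt A\wt X^j.F)(b')$$
If $A\in\Kill^{m+\mu}(b')$, this is zero for all $X$ and all $j\le\mu$, so $Z_A.F$ vanishes to order greater than $\mu$ at $b'$. Suppose $k_{m+\mu}(b')>N-\rho$, and extend a basis of $\Kill^{m+\mu}(b')$ to a basis of $\g$. In the resulting frame, every $\rho\times\rho$ minor contains such a column $Z_A.F$. All these minors then vanish to order greater than $\mu$ at $b'$, contrary to the choice of $U$.

Thus $k_{m+\mu}=k_{m+\mu+1}=N-\rho$ on $U$, and proposition \ref{prop.integrate} applies. Finally, $\rho(b')=\rho$ and $\mu(\pi(b'))\le\mu$ for $b'\in U$. So the degeneracy is locally bounded wherever it is finite, which gives the last assertion.
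\end{Pf}

Some hypothesis on the model is needed for a bound in terms of $n$. Let $\g$ have basis $X,Y_0,\dots,Y_l$, with nonzero brackets $[Y_i,X]=Y_{i-1}$ for $i\ge1$, and let $\p=\langle Y_1,\dots,Y_l\rangle$. The frame
$$\wt Y_i=\partial_{y_i},\qquad \wt X=\partial_x+\sum_{i<l}y_{i+1}\partial_{y_i}+\tfrac12y_0^2\,\partial_{y_l}$$
on $\RR^{l+2}$ defines a Cartan geometry over the $(x,y_0)$-plane. For $r\le l+1$, the algebra $\A_r$ is generated by $y_0,\dots,y_{r-1}$. So order $l=\dim G-2$ fails at every point, although $n=2$.

\section{Riemannian case}

Compactness of the isotropy allows the vector $X$ in proposition \ref{prop.count} to be chosen with a very small orbit. This saves almost $n$ derivatives.

\begin{proposition}
\label{prop.riem}
In a Riemannian geometry, if $b$ is $L$-regular and $\Sigma_L\neq0$, then
$$L<\nu+n+12(1+\log_2n)^2$$
\end{proposition}

\begin{Pf}
We may assume $L\geq n+12(1+\log_2n)^2$. Let $j=\lfloor6\log_2n\rfloor+1$, so that $2^j>n^6$. Let $\h=\p_{j+2}$, and let $H$ be the corresponding connected subgroup of $\mathrm{SO}(T_\CC)$. It is the complexification of a compact group, the identity component of the stabilizer of $\D^{j+1}K(b)$. Hence it is reductive.

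Let $Q$ be the span of the scalar polynomials $\lambda\circ\sigma$, for $\sigma\in\Sigma_j$ and $\lambda\in V^*_\CC$. It is $H$-invariant. Since $\dim\Sigma_j\le n^2$ and the values of symbols are $4$-tensors, $\dim Q\le n^6$.

Each irreducible summand of $T_\CC$ is spanned by the orbit of a highest weight vector. So $T_\CC$ has a basis $e_1,\dots,e_n$ in which each $e_i$ is a highest weight vector for some Borel subgroup of $H$. Let $x_1,\dots,x_n$ be the dual coordinates.

Choose $\sigma\in\Sigma_L$ and $\lambda$ with $f=\lambda\circ\sigma\neq0$, and let $x^\alpha$ be the lexicographically leading monomial of $f$. For $\beta\le\alpha$, the leading monomial of $\partial^\beta f$ is $x^{\alpha-\beta}$. So the symbols $\partial^\beta\sigma$ are linearly independent, and
$$\prod_i(\alpha_i+1)\le\dim G\le n^2$$
Put $I_0=\{i:0<\alpha_i<j\}$ and $I_1=\{i:\alpha_i\ge j\}$. Then $|I_0|+|I_1|\le2\log_2n$.

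We claim that $\dim\h e_i\le j$ for $i\in I_1$. Some derivative of $f$ lies in $Q$ and has leading monomial $x_i^j$, so it is nonzero at $e_i$. The submodule $E\subseteq S^jT_\CC$ generated by the highest weight vector $e_i^j$ is irreducible. It pairs nontrivially with $Q$, so it embeds in $Q^*$, and $\dim E\le n^6$. On the other hand, $E^*$ is the space of forms of degree $j$ restricted to the orbit $H[e_i]\subseteq\mathbf P(T_\CC)$. If this orbit has dimension $a$, then $a+1$ of the coordinates are algebraically independent on the cone over it. Thus $\dim E\geq\binom{j+a}{a}$. Since $\binom{2j}{j}\geq2^j>n^6$, we get $a<j$, and the claim follows.

Let $\sigma'$ be obtained by differentiating $\sigma$ exactly $\alpha_i$ times in $x_i$ for each $i\in I_0$. Its degree is at least $L-j|I_0|$, and $\lambda\circ\sigma'$ contains the monomial $\prod_{i\in I_1}x_i^{\alpha_i}$. So $\sigma'(X)\ne0$ for some $X$ in the span of $\{e_i:i\in I_1\}$. By the claim, $\dim\h X\le j|I_1|$.

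Corollary \ref{cor.sectional} now gives $Y$ and a symbol $\sigma''$, of degree $l\ge L-j|I_0|-2\geq j+2$, with $\sigma''(X)(X,Y,X,Y)\neq0$. The stabilizer of $X$ and $Y$ in $\h$ has codimension at most $j|I_1|+n$. Proposition \ref{prop.count}, with $c=j+2$, yields
$$L\le\nu+n+j(|I_0|+|I_1|+1)+3\le\nu+n+(6\log_2n+1)(2\log_2n+1)+3$$
which implies the desired bound.
\end{Pf}

\section{Homogeneity theorem}

\begin{definition}
A Cartan geometry is \emph{infinitesimally homogeneous of order $r$} if $\D^rK(B)$ is a single $P$-orbit.
\end{definition}

For a metric or a torsion-free connection, this says that $R,\nabla R,\dots,\nabla^rR$ have the same components at all points, in suitable frames belonging to $B$. It is also called $r$-curvature homogeneity.

\begin{theorem}
\label{thm.singer}
A Cartan geometry that is infinitesimally homogeneous of order $s$ is locally homogeneous. Thus order $3n$ suffices for reductive models, $2n$ for metrics, $5n$ for parabolic models, and $n+O(\log^2n)$ for Riemannian metrics.
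\end{theorem}

\begin{Pf}
For $1\le r\le s+1$, the map $\D^{r-1}K$ takes values in one orbit. The image of its differential is the tangent space to that orbit, which is already the image of the vertical vectors. Hence $k_r$ is constant and $\Kill^r(b)+\p=\g$ for all $b$. Proposition \ref{prop.stabilize}, with $L=s$ and $\nu=0$, gives $k_s=k_{s+1}$. By proposition \ref{prop.integrate}, the local Killing fields span every tangent space of $M$. Their orbits are therefore open, and $M$ is connected.
\end{Pf}

\section{Sharpness}

The following lemma detects Killing generators that do not integrate. In it, $u,z,y$ belong to a coordinate system centered at the point considered, and $O(r)$ denotes a tensor vanishing there to order at least $r$.

\begin{lemma}
\label{lemma.variation}
Let $Z$ be a local vector field and $c\neq0$. Suppose that a torsion-free connection $\nabla$, or a metric $g$, satisfies respectively
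$$\Lie_Z\nabla=c\,u^Lz\,\dd u^2\otimes\partial_y+O(L+2),\qquad \Lie_Zg=c\,u^Lz^2\,\dd u^2+O(L+3)$$
Then $\Kill^L(b)\neq\Kill^{L+1}(b)$ for $b$ over the origin.
\end{lemma}

\begin{Pf}
Call the Lie derivative $h$. The lift of $Z$ to the frame bundle is tangent to $B$ at $b$; in the metric case this holds because $h$ vanishes at the origin. Let $A$ be the value of $\omega_b$ on this lift. The algebra $\A_r$ is generated by the components of $R,\dots,\nabla^{r-1}R$. At $b$, the field $\wt A$ differentiates the components of $\nabla^rR$ into those of $\Lie_Z\nabla^rR$, which is the first variation of $\nabla^rR$ in the direction $h$.

Now $\nabla^rR$ depends on the $(r+1)$-jet of $\nabla$, or on the $(r+2)$-jet of $g$. So its variation vanishes at the origin for $r<L$. For $r=L$ only the derivatives of top order contribute. Up to sign, the variation of $(\nabla_u^LR)^y{}_{uzu}$ is $\partial_u^L\partial_zh^y_{uu}$, and that of $(\nabla^L_uR)_{uzuz}$ is $\frac12\partial_u^L\partial_z^2h_{uu}$. These are nonzero.
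\end{Pf}

In a locally homogeneous geometry every $k_r$ is constant. So by case (1) of proposition \ref{prop.stabilize}, a geometry with $\Kill^L(b)\ne\Kill^{L+1}(b)$ for some $b$ and some $L\geq\dim G$ is not locally homogeneous.

\begin{theorem}
\label{thm.affine}
Let $n\geq6$. There are real-analytic torsion-free connections in dimension $n$ of each of the following kinds:
\begin{enumerate}
\item at every point, some Killing generator of order $4n-13$ does not integrate;
\item the connection is infinitesimally homogeneous of order $3n-11$, but is not locally homogeneous.
\end{enumerate}
\end{theorem}

\begin{Pf}
Let $k=n-3$, and use coordinates $u,z,y,x_1,\dots,x_k$. Given functions $\alpha(u)$ and $\psi(u)$, put $\zeta=z-\alpha(u)$. On $\{\zeta>0\}$, let $\nabla^\psi$ be the flat connection plus the tensor
$$\frac{\dd u^2}{\zeta}\otimes\Big(\big(\psi(u)+\sum_je^{ju}x_j\big)\partial_y+\sum_je^{-ju}\partial_{x_j}\Big)$$
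Let $\mathcal V$ be the vector space of Lie derivatives of $\nabla^\psi$ along local vector fields, and write $\gamma=\dd u^2\otimes\partial_y$. For $f\in\{1,u,z\}$ and any function $a(u)$,
$$\Lie_{f\partial_{x_j}}\nabla^\psi=\frac{fe^{ju}}{\zeta}\,\gamma,\qquad
\Lie_{x_j\partial_y}\nabla^\psi=-\frac{e^{-ju}}{\zeta}\,\gamma,\qquad
\Lie_{a\partial_y}\nabla^\psi=a''\gamma$$
Since $z/\zeta=1+\alpha/\zeta$, the space $\mathcal V$ contains $\phi\gamma/\zeta$ for every $\phi$ in
$$\Phi=\mathrm{span}\{e^{ju},\ ue^{ju},\ \alpha e^{ju},\ e^{-ju}\ :\ 1\le j\le k\}$$

Suppose that $\phi(u)\gamma/\zeta\in\mathcal V$, and that $\phi$ vanishes to order exactly $L$ at $u_0$. Consider a point with $(u,z)=(u_0,z_0)$. Subtracting $\phi(u)\gamma/\zeta(u,z_0)\in\mathcal V$ leaves a tensor with leading term $c(u-u_0)^L(z-z_0)\gamma$, where $c\ne0$. By lemma \ref{lemma.variation}, $\Kill^L\neq\Kill^{L+1}$ over that point.

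For (1), take $\alpha=u^2$ and $\psi=0$. Then $\dim\Phi=4k$. At any $u_0$, some nonzero $\phi\in\Phi$ vanishes to order at least $4k-1=4n-13$, and this order is finite by analyticity.

For (2), take $\alpha=0$. The connection $\nabla^0$ is locally homogeneous, because its Killing fields
$$\partial_y,\qquad z\partial_{x_j}-j^{-2}e^{ju}\partial_y,\qquad z\partial_z-2y\partial_y-\sum x_j\partial_{x_j},\qquad W=\partial_u-\sum jx_j\partial_{x_j}$$
span every tangent space. Now $\Phi$ is the solution space of an equation of order $3k$ with constant coefficients. So for any $\psi$ and $u_0$, there is $\phi\in\Phi$ such that $\psi-\phi$ vanishes to order at least $3k$ at $u_0$. The flows of $\partial_{x_j}$, $u\partial_{x_j}$ and $x_j\partial_y$ preserve $u$, and a composition of them carries $\nabla^\psi$ to $\nabla^{\psi-\phi}$. The latter has the same $(3k-1)$-jet as $\nabla^0$ along $\{u=u_0\}$. Hence $\nabla^\psi$ is infinitesimally homogeneous of order $3k-2=3n-11$.

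Finally, $\Lie_W\nabla^\psi=\psi'\gamma/\zeta$. With $\psi=u^{L+1}$, we get $\Kill^L\ne\Kill^{L+1}$ over $\{u=0\}$. For $L\geq\dim G$, this rules out local homogeneity.
\end{Pf}

Since $L$ is arbitrary in the last paragraph, no order depending only on the model works at all points, even for analytic geometries. So the term $\mu(x)$ cannot be omitted from theorem \ref{thm.frobenius}.

\begin{theorem}
\label{thm.metric}
Let $p,q\geq2$ and $n=p+q\geq6$. There are real-analytic metrics of signature $(p,q)$ of each of the following kinds:
\begin{enumerate}
\item at every point, some Killing generator of order $3n-13$ does not integrate;
\item the metric is infinitesimally homogeneous of order $2n-11$, but is not locally homogeneous.
\end{enumerate}
\end{theorem}

\begin{Pf}
Let $k=n-4$, and use coordinates $u,\bar u,z,\bar z,x_1,\dots,x_k$. Let $\eta=\sum\epsilon_j\dd x_j^2$, with $\epsilon_j=\pm1$, have signature $(p-2,q-2)$. Given functions $\alpha,\psi,w_1,\dots,w_k$ of $u$, put $\zeta=z-\alpha(u)$. On $\{\zeta>0\}$, let
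$$g_\psi=2\,\dd u\,\dd\bar u+2\,\dd z\,\dd\bar z+\eta+\Big(\psi+\sum_jw_jx_j\Big)\gamma,\qquad\gamma=2\,\dd u\,\frac{\dd\zeta}{\zeta}$$
This metric has signature $(p,q)$. Let $\mathcal V$ be its space of Lie derivatives along local vector fields. The fields $a(u,z)\partial_{\bar u}$ and $a(u)\partial_{\bar z}$ show that $\mathcal V$ contains $\dd u\,\dd a$ for all $a(u,z)$, and $a\,\dd u\,\dd z$ for all $a(u)$. It therefore contains $a\,\dd u^2$ and $az\,\dd u^2$ for all $a(u)$.

For $f\in\{1,u,z\}$, the field
$$Z_{f,j}=f\partial_{x_j}-\epsilon_jx_j(f_u\partial_{\bar u}+f_z\partial_{\bar z})$$
preserves $u$, $z$ and the first three terms of $g_\psi$. Its Lie derivative on $g_\psi$ is thus $fw_j\gamma$. Since $z\gamma=\alpha\gamma+2\,\dd u\,\dd\zeta$, the space $\mathcal V$ contains $\phi\gamma$ for every $\phi$ in
$$\Phi=\mathrm{span}\{w_j,\ uw_j,\ \alpha w_j\ :\ 1\le j\le k\}$$

Suppose that $\phi(u)\gamma\in\mathcal V$, and that $\phi'$ vanishes to order exactly $L$ at $u_0$. Since
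$$\phi\gamma=2\,\dd u\,\dd(\phi\log\zeta)-2\phi'\log\zeta\,\dd u^2$$
we have $\phi'\log\zeta\,\dd u^2\in\mathcal V$. Consider a point with $(u,z)=(u_0,z_0)$. We may subtract from $\log\zeta$ its Taylor polynomial of degree one in $z-z_0$ and remain in $\mathcal V$. The result has leading term $c(u-u_0)^L(z-z_0)^2\dd u^2$, where $c\neq0$. By lemma \ref{lemma.variation}, $\Kill^L\ne\Kill^{L+1}$ over that point.

For (1), take $\alpha=u^2$, $\psi=0$ and $w_j=e^{ju}$. The derivatives of elements of $\Phi$ form a space of dimension $3k$. So at any $u_0$, some nonzero $\phi'$ vanishes to a finite order $L\ge3k-1=3n-13$.

For (2), take $\alpha=0$. Choose $C\in\mathfrak{so}(\eta)$ with distinct complex eigenvalues, as a generic element has, and let $\chi$ be its characteristic polynomial. Let $w(0)$ be a cyclic row vector for $C$, and put $w(u)=w(0)e^{uC}$. Then $\Phi$ is the solution space of $\chi(\dd/\dd u)^2\phi=0$, an equation of order $2k$. The metric $g_0$ is locally homogeneous, because its Killing fields
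$$\partial_{\bar u},\qquad\partial_{\bar z},\qquad z\partial_z-\bar z\partial_{\bar z},\qquad Z_{z,j}-\Big(\int w_j\,\dd u\Big)\partial_{\bar z},\qquad W=\partial_u-\sum(Cx)_j\partial_{x_j}$$
span every tangent space. The flows of $Z_{1,j}$ and $Z_{u,j}$ preserve $u$, and their compositions carry $g_\psi$ to $g_{\psi-\phi}$ for any $\phi\in\Phi$. Given $u_0$, we can choose $\phi$ so that $g_{\psi-\phi}$ has the same $(2k-1)$-jet as $g_0$ along $\{u=u_0\}$. Hence $g_\psi$ is infinitesimally homogeneous of order $2k-3=2n-11$.

Finally, $\Lie_Wg_\psi=\psi'\gamma$. With $\psi=u^{L+2}$ and $L\ge\dim G$, we get $\Kill^L\neq\Kill^{L+1}$ over $\{u=0\}$, so $g_\psi$ is not locally homogeneous.
\end{Pf}

It is remarked in \cite{gn2} that no Riemannian manifold was known to be $1$-curvature homogeneous without being locally homogeneous, and I have not found one in the later literature. The last theorem provides such manifolds in every dimension $n\geq5$.

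\begin{theorem}
\label{thm.riem}
For $n\geq4$, there is a real-analytic Riemannian metric on $\RR^n$ that is infinitesimally homogeneous of order $n-4$ but not locally homogeneous. At every point, some Killing generator of order $n-3$ does not integrate.
\end{theorem}

\begin{Pf}
Let $f_1(t),\dots,f_{n-1}(t)$ be a moving orthonormal basis of $\RR^{n-1}$ solving the Frenet equations $f_j'=\kappa_jf_{j+1}-\kappa_{j-1}f_{j-1}$, with
$$\kappa_0=\kappa_{n-1}=0,\qquad\kappa_1=\dots=\kappa_{n-3}=1,\qquad\kappa_{n-2}=2+\sin t$$
Let $S(t)$ be the orthogonal projection onto $\RR f_1(t)$. Solve $E'=SE$ with $E(0)=I$, and put $g=\dd t^2+|E(t)\,\dd x|^2$. In the orthonormal frame $e_0,\dots,e_{n-1}$ dual to $(\dd t,E\,\dd x)$, we have, for $i,j\ge1$,
$$\nabla_{e_0}e_0=\nabla_{e_0}e_i=0,\qquad\nabla_{e_i}e_0=Se_i,\qquad\nabla_{e_i}e_j=-S_{ij}e_0$$
So the components of $\nabla^rR$ are $\mathrm O(n-1)$-equivariant polynomials in $S,S',\dots,S^{(r+1)}$. For $i\le n-3$, the matrix of $S^{(i)}$ in the basis $f_j(t)$ is constant. This gives infinitesimal homogeneity of order $n-4$.

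The Ricci operator sends $e_0$ to $-e_0$, and equals $-(S'+S)$ on $e_0^\perp$. The eigenvalues of the latter are $0$ and $-(1\pm\sqrt5)/2$. Hence local isometries preserve $\pm e_0$, and then $\pm f_1$, which spans the image of $\nabla e_0$. They therefore preserve the Frenet curvature $\kappa_{n-2}$, so every local Killing field is orthogonal to $e_0$. On the other hand, $\Kill^{n-3}(b)+\p=\g$ for all $b$, as in the proof of theorem \ref{thm.singer}.
\end{Pf}

Thus the least order for which Singer's theorem holds for all Riemannian $n$-manifolds lies between $n-3$ and $n+O(\log^2n)$. The methods above do not settle the following.

\begin{question}
\label{question}
For Riemannian metrics, do Killing generators of order $n+O(1)$ integrate on an open dense set? What are the best leading constants in theorems \ref{thm.frobenius} and \ref{thm.singer} for Lorentzian metrics and for parabolic models?
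\end{question}

\begin{thebibliography}{99}

\bibitem{singer} I.~M. Singer, Infinitesimally homogeneous spaces, \emph{Comm. Pure Appl. Math.} 13 (1960).

\bibitem{nomizu} K. Nomizu, On local and global existence of Killing vector fields, \emph{Ann. of Math.} 72 (1960).

\bibitem{gromov.rgs} M. Gromov, Rigid transformations groups, in \emph{G\'eom\'etrie diff\'erentielle (Paris, 1986)}, Hermann, 1988.

\bibitem{melnick} K. Melnick, A Frobenius theorem for Cartan geometries, with applications, \emph{Enseign. Math.} 57 (2011); arXiv:0812.0624.

\bibitem{pecastaing} V. Pecastaing, On two theorems about local automorphisms of geometric structures, \emph{Ann. Inst. Fourier} 66 (2016); arXiv:1402.5048.

\bibitem{frances} C. Frances, Variations on Gromov's open-dense orbit theorem, arXiv:1605.05755.

\bibitem{karlhede} A. Karlhede, A review of the geometrical equivalence of metrics in general relativity, \emph{Gen. Relativity Gravitation} 12 (1980).

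\bibitem{ps} F. Podest\`a and A. Spiro, \emph{Introduzione ai gruppi di trasformazioni}, preprint series, Universit\`a di Ancona, 1996.

\bibitem{yamato} K. Yamato, Algebraic Riemann manifolds, \emph{Nagoya Math. J.} 115 (1989).

\bibitem{gromov.pdr} M. Gromov, \emph{Partial differential relations}, Springer, 1986.

\bibitem{bls} T. Burness, M. Liebeck and A. Shalev, The length and depth of compact Lie groups, \emph{Math. Z.} 294 (2020).

\bibitem{gn1} P. Gilkey and S. Nik\v cevi\'c, Complete $k$-curvature homogeneous pseudo-Riemannian manifolds, arXiv:math/0405024.

\bibitem{mp} R. Milson and N. Pelavas, The curvature homogeneity bound for Lorentzian four-manifolds, arXiv:0711.3851.

\bibitem{jentsch} T. Jentsch, An estimate for the Singer invariant via the Jet Isomorphism Theorem, arXiv:1510.00631; The minimal polynomial of a Riemannian $\mathfrak C_0$-space, arXiv:2601.08827.

\bibitem{meusers} C. Meusers, High Singer invariant and equality of curvature, \emph{Bull. Belg. Math. Soc. Simon Stevin} 9 (2002).

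\bibitem{sharpe} R.~W. Sharpe, \emph{Differential geometry: Cartan's generalization of Klein's Erlangen program}, Springer, 1997.

\bibitem{gn2} P. Gilkey and S. Nik\v cevi\'c, Complete $k$-curvature homogeneous pseudo-Riemannian manifolds $0$-modeled on an indecomposible symmetric space, arXiv:math/0504050.

\end{thebibliography}

\end{document}
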